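\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools,enumitem}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}
\usepackage{hyperref}
\usepackage[lite]{amsrefs}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand*{\CC}{\mathbb C}
\newcommand*{\ZZ}{\mathbb Z}
\newcommand*{\NN}{\mathbb N}
\newcommand*{\TT}{\mathbb T}
\newcommand*{\GG}{\mathbb G}
\newcommand*{\LL}{\mathbb L}
\newcommand*{\HH}{\mathbb H}
\newcommand*{\SUq}[1]{\mathrm{SU}_q(#1)}
\newcommand*{\Bound}{\mathbb B}
\newcommand*{\Comp}{\mathbb K}
\newcommand*{\Cont}{\mathrm C}
\newcommand*{\Cst}{\mathrm C^*}
\newcommand*{\Id}{\mathrm{id}}
\newcommand*{\cb}{\mathrm{cb}}
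\newcommand*{\Hils}{\mathcal H}
\newcommand*{\Kils}{\mathcal K}
\newcommand*{\vtens}{\mathbin{\bar\otimes}}
\newcommand*{\defeq}{\mathrel{\vcentcolon=}}
\newcommand*{\conj}[1]{\overline{#1}}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Injectivity without the approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We construct a compact quantum group whose von Neumann algebra is
  injective and whose discrete dual lacks the approximation property
  of Haagerup and Kraus.  So the theorem of Kraus and Ruan that
  characterises this property through the von Neumann algebra fails
  without unimodularity.  The example is monoidally equivalent to a
  quantum SU(5) group.
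\end{abstract}

\subjclass[2020]{46L67, 46L07}
\keywords{quantum group, approximation property, injective von
  Neumann algebra, fibre functor, monoidal equivalence}

\maketitle

\section{Introduction}
\label{sec:introduction}

The reduced \(\Cst\)-algebra \(\Cont(\GG)\) and the von Neumann
algebra \(L^\infty(\GG)\) of a compact quantum group~\(\GG\) are the
group algebras of its discrete dual~\(\widehat\GG\).  Each of these
three objects has its own approximation property.  The dual has the
\emph{approximation property} (AP) if~\(1\) is a weak\(^*\) limit of
elements of the Fourier algebra in the space of completely bounded
multipliers.  A \(\Cst\)-algebra~\(A\) has the \emph{operator
  approximation property} (OAP) if there is a net of bounded
finite-rank maps \(T_i\colon A\to A\) with
\((\Id\otimes T_i)(X)\to X\) in norm for all
\(X\in\Comp(\ell^2)\otimes A\).  The W\(^*\)OAP for a von Neumann
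algebra~\(M\) asks for normal finite-rank maps and weak\(^*\)
convergence on \(\Bound(\ell^2)\vtens M\).  It is much weaker than
injectivity.

These three properties are equivalent for discrete groups by a
theorem of Haagerup and Kraus~\cite{Haagerup-Kraus}.  Kraus and
Ruan~\cite{Kraus-Ruan} extended this to the case
where~\(\widehat\GG\) is unimodular, that is, \(\GG\) is of Kac type.
For general~\(\GG\), AP still implies the other two properties (see
\cite{DKV}*{Proposition~6.12}).  Whether the W\(^*\)OAP implies AP
has remained open.  Daws, Krajczok and Voigt get a converse after
strengthening the W\(^*\)OAP by a condition that involves
\(\ell^\infty(\widehat\GG)\) (see \cite{DKV}*{Theorem~6.16}).  The
same gap is familiar for amenability and weak amenability (see
\cite{Brannan}*{Section~6}).  For instance, injectivity of
\(L^\infty(\GG)\) implies amenability of~\(\widehat\GG\) in the Kac
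case~\cite{Ruan}, whereas the general results in
\cites{Soltan-Viselter, Crann-Neufang} need a conditional expectation
with extra properties.  Here we show that even injectivity of
\(L^\infty(\GG)\) does not imply~AP.

Our example is built from one vector in~\(\CC^7\).  Throughout this
article,
\[
  q\defeq\sqrt2-1,\qquad [n]\defeq\frac{q^{-n}-q^n}{q^{-1}-q}.
\]
So \([2]=\sqrt8\) and \([3]=7\).  Let \(r\defeq\sqrt{2+2\sqrt2}\) and
let \(\mu=\exp(\mathrm i\theta)\) with
\(2\cos\theta=-\sqrt{1+\sqrt2}\).  Define a unit vector
\(f\in\ell^2(\ZZ/7)\) by
\begin{equation}
  \label{eq:f}
  \bigl(f(0),\dotsc,f(6)\bigr)
  \defeq (r^2+6)^{-1/2}\cdot
  (r,\mu,\mu,\conj\mu,\mu,\conj\mu,\conj\mu).
\end{equation}
This vector is due to Appleby~\cite{Appleby}, who used it to produce
\(49\) equiangular lines in~\(\CC^7\).  Let \(V\defeq\ell^2(\ZZ/7)\)
with its standard basis~\((e_a)\) and let
\begin{equation}
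  \label{eq:omega}
  \omega\defeq\sum_{a+b+c=0} f(a+2b+4c)\,e_a\otimes e_b\otimes e_c
  \in V^{\otimes3}.
\end{equation}
Let \(\Pol(\LL)\) be the universal unital \(^*\)-algebra generated by
the entries of a unitary \(7\times7\)-matrix~\(v\) with
\begin{equation}
  \label{eq:L_relation}
  v_{14}v_{24}v_{34}(\omega\otimes1)=\omega\otimes1
\end{equation}
in leg numbering notation.  We shall see that this defines a compact
quantum group~\(\LL\) of Kac type that is monoidally equivalent to
\(\SUq3\).  In other words, \(\LL\)~comes from a unitary fibre
functor~\(\Phi\) on \(\Rep\SUq3\).

Now embed \(\SUq3\) into \(\SUq5\) as the lower right corner.
Restriction to \(\SUq3\) followed by~\(\Phi\) is a unitary fibre
functor on \(\Rep\SUq5\).  From now on, \(\GG\)~denotes the compact
quantum group associated to this functor by Tannaka--Krein
duality~\cite{Woronowicz}.  Its fundamental representation~\(u\) acts
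on \(\CC^2\oplus V\).  It has dimension~\(9\) and quantum dimension
\([5]=41\).

\begin{theorem}
  \label{the:injective}
  The von Neumann algebra \(L^\infty(\GG)\) is injective.  In
  particular, it has the \textup{W}\(^*\)\textup{OAP}.
\end{theorem}

\begin{theorem}
  \label{the:no_AP}
  The \(\Cst\)-algebra \(\Cont(\GG)\) does not have the \textup{OAP},
  and the discrete quantum group~\(\widehat\GG\) does not have
  \textup{AP}.
\end{theorem}

Amenability and weak amenability imply AP.  So the corresponding
results for these two properties do not extend beyond the Kac case
either.  Our example does not decide whether the OAP of the reduced
\(\Cst\)-algebra of a compact quantum group implies AP for its dual,
or whether nuclearity implies amenability.

Fibre functors that factor through a quantum subgroup are used by
Neshveyev and Yamashita~\cite{Neshveyev-Yamashita} to classify
quantum groups of \(\mathrm{SU}(n)\) type.  Their functors preserve
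the classical dimensions, and ours does not.  Vaes and
Valvekens~\cite{Vaes-Valvekens} define quantum groups by relations
like~\eqref{eq:L_relation}, with vectors that come from triangle
presentations.  The proof of Theorem~\ref{the:injective} uses the
linking algebras of Bichon, De Rijdt and Vaes~\cite{BDV}, which Vaes
and Vergnioux~\cite{Vaes-Vergnioux} applied to transfer exactness
along monoidal equivalences.  We need matrices of size~\(5\) so that
two opposite \(3\times3\)-corners share only one entry.

Theorem~\ref{the:no_AP} is a rank-two phenomenon, like Arano's
central property~(T) for the dual of \(\SUq3\) (see~\cite{Arano}).
Its proof adapts the method of Lafforgue~\cite{Lafforgue} and
Lafforgue--de la Salle~\cite{Lafforgue-dlS} for \(\mathrm{SL}_3\),
which was carried over to \(\tilde A_2\)-buildings in~\cite{LSW}.  We
need a trace for this, and so the estimates take place in~\(\LL\).
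Since \(\widehat\LL\) is a quotient of~\(\widehat\GG\) and not a
subgroup, the permanence results for~AP do not apply.  We get around
this by constructing a completely positive section for the quotient
map \(\Cont(\GG)\to\Cont(\LL)\) on a large subalgebra.

\section{The fibre functor}
\label{sec:fibre}

We begin with the property of~\(f\) found in~\cite{Appleby}.  It is
short enough to check here.  Let \(\zeta\defeq\exp(2\pi\mathrm i/7)\).

\begin{lemma}
  \label{lem:overlaps}
  We have \(f(2x)=f(x)\) for all \(x\in\ZZ/7\), and
  \[
    \abs[\bigg]{\sum_{x\in\ZZ/7}\conj{f(x)}f(x+k)\zeta^{jx}}^2
    =\frac18\qquad\text{for all }(j,k)\in(\ZZ/7)^2\setminus\{(0,0)\}.
  \]
\end{lemma}

\begin{proof}
  The first claim is clear.  For the second, we drop the normalising
  factor in~\eqref{eq:f}.  Since \(r^2+6=\sqrt8\,(1+2\sqrt2)\), the
  sums should then have absolute value \(1+2\sqrt2\).  If \(k=0\) and
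  \(j\neq0\), the sum is \(r^2-1=1+2\sqrt2\).  If the claim holds for
  some \(k\neq0\) and all~\(j\), then it holds for \(2k\) and~\(-k\).
  So it remains to treat \(k=1\).  The function
  \(g(x)\defeq\conj{f(x)}f(x+1)\) has the values
  \[
    (r\mu,1,\conj\mu^2,\mu^2,\conj\mu^2,1,r\mu).
  \]
  The squared absolute value of its Fourier transform is the Fourier
  transform of \(A(m)\defeq\sum_x\conj{g(x)}g(x+m)\).  We find
  \(A(0)=5+2r^2=(1+2\sqrt2)^2\) and
  \begin{align*}
    A(\pm1)&=2r\cos\theta+2\cos2\theta+2\cos4\theta+r^2,\\
    A(\pm2)=A(\pm3)&=4r\cos\theta\cos2\theta+2\cos2\theta+1.
  \end{align*}
  Both expressions vanish because \(2r\cos\theta=-2-\sqrt2\),
  \(2\cos2\theta=\sqrt2-1\) and \(2\cos4\theta=1-2\sqrt2\).
\end{proof}

Let \(\omega_{abc}\) be the coefficients of~\(\omega\).  Define
\[
  M\colon V\otimes\conj V\to\conj V\otimes V,\qquad
  e_a\otimes\conj{e_{a'}}\mapsto
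  \sum_{b,c,c'}\conj{\omega_{abc}}\,\omega_{bc'a'}\,
  \conj{e_c}\otimes e_{c'}.
\]
Let~\(E\) be \(7\) times the orthogonal projection onto the line
through \(\sum_a e_a\otimes\conj{e_a}\).

\begin{lemma}
  \label{lem:web_relations}
  The vector~\(\omega\) satisfies
  \begin{equation}
    \label{eq:web_relations}
    \omega_{abc}=\omega_{bca},\qquad
    \sum_{b,c}\omega_{abc}\conj{\omega_{a'bc}}=\delta_{a,a'},\qquad
    8M^*M=1+E.
  \end{equation}
\end{lemma}

\begin{proof}
  The first equation holds because \(b+2c+4a=4(a+2b+4c)\)
  in~\(\ZZ/7\).  The second one holds because \(\norm{f}=1\) and
  \(\omega_{a,-a-c,c}=f(2c-a)\).  The coefficient of~\(M\) above
  vanishes unless \(a-a'=c'-c\).  Call this difference~\(k\).
  Then~\(M\) is a direct sum of \(7\times7\)-blocks indexed
  by~\(k\), and the \(c,a\)th entry of the \(k\)th block is
  \[
    \conj{f(2c-a)}\,f(3a+c-2k)=\conj{f(x)}\,f(x+3k),
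    \qquad x\defeq 2c-a.
  \]
  Here we have doubled the argument in the second factor.  Up to a
  permutation of the rows, this matrix is circulant.  By
  Lemma~\ref{lem:overlaps}, all singular values of~\(M\) are
  \(1/\sqrt8\), with one exception.  The exception is the singular
  value~\(1\) for the constant vector in the block \(k=0\), that is,
  for \(\sum_a e_a\otimes\conj{e_a}\).  This gives the third equation.
\end{proof}

Let~\(v_0\) be the fundamental representation of \(\SUq3\).
Let~\(\omega_0\) be an invariant vector of norm~\(\sqrt7\)
in~\(v_0^{\otimes3}\); it is unique up to a phase.

\begin{proposition}
  \label{pro:fibre_functor}
  There is a unitary fibre functor~\(\Phi\) on \(\Rep\SUq3\) with
  \(\Phi(v_0)=V\) and \(\Phi(\omega_0)=\omega\).  The associated
  compact quantum group is~\(\LL\), and it is of Kac type.
\end{proposition}

\begin{proof}
  A \emph{web} is an oriented planar trivalent graph, possibly with
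  loose ends, in which each vertex is a source or a sink.
  Kuperberg~\cite{Kuperberg} interprets webs as intertwiners between
  tensor products of \(v_0\) and~\(\conj{v_0}\).  They span these
  intertwiner spaces and obey three relations, which suffice to
  evaluate any closed web: a circle is~\([3]\), a bigon is \(-[2]\)
  times a strand, and a square is the sum of its two resolutions.  We
  use standard solutions of the conjugate equations for cups and
  caps, and we rescale the two vertices to \([2]^{1/2}\omega_0\) and
  its adjoint.  Then the bigon becomes \(+[2]\) times a strand.  So
  the two scaling factors have product~\(-1\), and the other two
  relations do not change.  Now reflecting a web and reversing its
  arrows corresponds to taking the adjoint.

  We may also interpret webs as linear maps between tensor products
  of \(V\) and~\(\conj V\), using the usual duality of Hilbert spaces
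  and the vertices \([2]^{1/2}\omega\) and \([2]^{1/2}\omega^*\).
  This is well defined by the first equation
  in~\eqref{eq:web_relations}.  The other two equations and
  \(\dim V=[3]\) give the same three relations.  So closed webs have
  the same value in both interpretations.  A linear
  combination~\(X\) of webs vanishes in either interpretation if and
  only if the trace of~\(X^*X\) vanishes, and this trace is a linear
  combination of closed webs.  Hence both interpretations have the
  same kernel.  This defines a unitary tensor functor on tensor
  products of \(v_0\) and~\(\conj{v_0}\).  It extends to subobjects
  and direct sums.

  The intertwiners between tensor powers of~\(v_0\) are generated by
  \(\omega_0\) and~\(\omega_0^*\), and every irreducible
  representation occurs in such a tensor power.  Therefore, the
  Tannaka--Krein construction for~\(\Phi\) gives the universal
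  \(^*\)-algebra with the relation~\eqref{eq:L_relation}
  (see~\cite{Woronowicz}).  The generating representation~\(v\) has
  dimension~\(7\) and quantum dimension \([3]=7\).  Thus~\(\LL\) is
  of Kac type.
\end{proof}

\section{The von Neumann algebra}
\label{sec:vN}

Each of the categories \(\Rep\SUq5\) and \(\Rep\SUq3\) now has two
unitary fibre functors.  We label the forgetful functor by~\(0\) and
the one defined through~\(\Phi\) by~\(1\).  Let \(P_{ij}\)
and~\(R_{ij}\) for \(i,j\in\{0,1\}\) be the resulting linking
\(^*\)-algebras for these two categories (see \cites{BDV, Bichon}).
Thus
\[
  P_{00}=\Pol(\SUq5),\quad P_{11}=\Pol(\GG),\quad
  R_{00}=\Pol(\SUq3),\quad R_{11}=\Pol(\LL).
\]
We recall their structure.  The algebra~\(R_{ij}\) is spanned by the
entries of unitary matrices~\(x^{ij}\) for \(x\in\Rep\SUq3\).  These
map the \(j\)th fibre of~\(x\) to the \(i\)th fibre, and they are
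natural in~\(x\) and compatible with tensor products.  There are
coassociative \(^*\)-homomorphisms
\[
  \Delta\colon R_{ik}\to R_{ij}\otimes R_{jk},\qquad
  (\Id\otimes\Delta)(x^{ik})=x^{ij}_{12}x^{jk}_{13}.
\]
Each~\(R_{ij}\) has a faithful state~\(h\), which kills the entries
of~\(x^{ij}\) for non-trivial irreducible~\(x\).  So
\((h\otimes\Id)\Delta=h(\cdot)1\) and
\((\Id\otimes h)\Delta=h(\cdot)1\).  All this holds for~\(P_{ij}\) as
well.  The algebras \(P_{ij}\) and~\(R_{ij}\) are generated by the
entries of the matrices \(u^{ij}\) and~\(v^{ij}\) for the fundamental
representations.  Restriction gives surjections
\[
  P_{ij}\to R_{ij},\qquad u^{ij}\mapsto 1_2\oplus v^{ij},
\]
which commute with~\(\Delta\).  We use them to view
\(^*\)-representations of~\(R_{ij}\) as \(^*\)-representations
of~\(P_{ij}\).

Let \(\Lambda_{ij}\) and~\(\lambda_{ij}\) be the GNS representations
of \((P_{ij},h)\) and \((R_{ij},h)\), respectively.  We abbreviate
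\(\sigma*\tau\defeq(\sigma\otimes\tau)\circ\Delta\) and write
\(\sigma\approx\tau\) for quasi-equivalence.  The product~\(*\) is
associative and respects quasi-equivalence and weak containment.
Fell's absorption principle takes the following form:

\begin{lemma}
  \label{lem:Fell}
  Let \(\sigma\) and~\(\tau\) be non-zero unital
  \(^*\)-representations of \(R_{ij}\) and~\(R_{jk}\).  Then
  \(\lambda_{ij}*\tau\approx\lambda_{ik}\approx\sigma*\lambda_{jk}\).
  The same holds with \(P\) and~\(\Lambda\) instead of \(R\)
  and~\(\lambda\).
\end{lemma}

\begin{proof}
  Let~\(\Omega\) be the cyclic vector of~\(\lambda_{ij}\) and
  let~\((\xi_n)\) be an orthonormal basis for the space of~\(\tau\).
  By the invariance of~\(h\), the vectors \(\Omega\otimes\xi_n\)
  generate orthogonal copies of~\(\lambda_{ik}\) in
  \(\lambda_{ij}*\tau\).  They span a dense subspace because
  \(\Delta(R_{ik})(1\otimes R_{jk})\) spans \(R_{ij}\otimes R_{jk}\),
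  which follows from the unitarity of the matrices~\(x^{jk}\).
  Similarly, \((R_{ij}\otimes1)\Delta(R_{ik})\) spans
  \(R_{ij}\otimes R_{jk}\).  Then so does its adjoint, and this gives
  the claim for \(\sigma*\lambda_{jk}\).
\end{proof}

We need some facts about the \(^*\)-representations of
\(\Pol(\SUq n)\).  Let~\(T_n\) be the diagonal torus in
\(\mathrm{SU}(n)\) and let \(w_n\in S_n\) be the longest permutation.
Each \(t\in T_n\) gives a character~\(\chi_t\).
Soibelman~\cite{Soibelman} attaches an irreducible
representation~\(\vartheta_w\) on a Hilbert space~\(\Hils_w\) to each
\(w\in S_n\).  It is the \(*\)-product of the representations for the
simple reflections in a reduced word for~\(w\).  These
representations have the following properties:
\begin{enumerate}
\item \(\vartheta_w*\vartheta_{w'}\cong\vartheta_{ww'}\) if the
  lengths of \(w\) and~\(w'\) add up to the length of~\(ww'\), and
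  \(\chi_t*\vartheta_w\cong\vartheta_w*\chi_{w^{-1}tw}\) (see
  \cite{RY}*{Theorem~3.3} and~\cite{Neshveyev-Tuset});
\item the representation
  \(\varrho_n\defeq\int^\oplus_{T_n}\vartheta_{w_n}*\chi_t\,\mathrm dt\)
  generates \(L^\infty(T_n)\vtens\Bound(\Hils_{w_n})\) and is
  quasi-equivalent to the GNS representation of the Haar state.
\end{enumerate}
The second property comes from the work of Reshetikhin and Yakimov.
By \cite{RY}*{Proposition~4.3}, the image of~\(\varrho_n\) contains,
for each dominant weight, the corresponding character of~\(T_n\)
tensored with an injective positive operator.  Polar decomposition
then gives \(L^\infty(T_n)\), and irreducibility gives all
decomposable operators.  By \cite{RY}*{Theorem~5.2}, the Haar state
comes from a faithful normal state on this von Neumann algebra.

Let \(w\defeq(13)(24)\in S_5\).

\begin{lemma}
  \label{lem:big_cell}
  Let~\(\sigma\) be a \(^*\)-representation of~\(R_{00}\) with
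  \(\sigma\approx\lambda_{00}\).  Then
  \(\sigma*\vartheta_w*\sigma\approx\Lambda_{00}\), and
  \[
    (\sigma*\vartheta_w*\sigma)(P_{00})''
    =\sigma(R_{00})''\vtens\Bound(\Hils_w)\vtens\sigma(R_{00})''.
  \]
\end{lemma}

\begin{proof}
  Both claims only depend on the quasi-equivalence class
  of~\(\sigma\).  So we may assume \(\sigma=\varrho_3\).  Our
  embedding maps~\(w_3\) to the transposition \((35)\), and
  \(w_3ww_3=w_5\).  The lengths add up because \(3+4+3=10\).  Hence
  the fibre of \(\varrho_3*\vartheta_w*\varrho_3\) at
  \((t,t')\in T_3\times T_3\) is
  \[
    \vartheta_{w_3}*\chi_t*\vartheta_w*\vartheta_{w_3}*\chi_{t'}
    \cong\vartheta_{w_5}*\chi_{\gamma(t,t')},\qquad
    \gamma(t,t')\defeq(ww_3)^{-1}t(ww_3)\cdot t'.
  \]
  The first factor in \(\gamma(t,t')\) runs through the diagonal
  matrices of determinant~\(1\) in the upper left
  \(3\times3\)-corner.  The second one runs through those in the
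  lower right corner.  Any element of~\(T_5\) is a product of two
  such matrices in a unique way.  So
  \(\gamma\colon T_3\times T_3\to T_5\) is an isomorphism of compact
  groups.  Direct integrals with equivalent fibres are equivalent
  through a decomposable unitary.  Therefore,
  \(\varrho_3*\vartheta_w*\varrho_3\) is equivalent to~\(\varrho_5\)
  and generates all decomposable operators over \(T_3\times T_3\).
  This is the assertion.
\end{proof}

\begin{proposition}
  \label{pro:vN}
  Let \(N_{ij}\defeq\lambda_{ij}(R_{ij})''\).  Then
  \(L^\infty(\GG)\cong N_{10}\vtens\Bound(\Hils_w)\vtens N_{01}\).
\end{proposition}

\begin{proof}
  Let \(\varrho\defeq\lambda_{10}*\vartheta_w*\lambda_{01}\).  Lemmas
  \ref{lem:Fell} and~\ref{lem:big_cell} give
  \[
    \varrho\approx
    \lambda_{10}*\lambda_{00}*\vartheta_w*\lambda_{00}*\lambda_{01}
    \approx\lambda_{10}*\Lambda_{00}*\lambda_{01}\approx\Lambda_{11}.
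  \]
  So \(L^\infty(\GG)\cong\varrho(P_{11})''\), and the latter is
  contained in \(N_{10}\vtens\Bound(\Hils_w)\vtens N_{01}\).  We
  compare the commutants.  Let \(X\in\varrho(P_{11})'\) be
  self-adjoint.  Then \(1\otimes X\otimes1\) commutes with the
  representation
  \[
    \lambda_{01}*\varrho*\lambda_{10}=\sigma*\vartheta_w*\sigma,
    \qquad\sigma\defeq\lambda_{01}*\lambda_{10}\approx\lambda_{00},
  \]
  which acts on a tensor product of five Hilbert spaces.  By
  Lemma~\ref{lem:big_cell}, \(1\otimes X\otimes1\) commutes with
  \(\Bound(\Hils_w)\) on the third factor and with \(\sigma(R_{00})\)
  on the first two factors.  So it commutes with the entries of the
  matrix product of \(v^{01}\), acting on the first factor,
  and~\(v^{10}\), acting on the second.  It also commutes with all
  operators on the first factor.  Since~\(v^{01}\) is unitary, it
  commutes with the entries of~\(v^{10}\) on the second factor and
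  hence with~\(N_{10}\).  The last two factors show in the same way
  that it commutes with~\(N_{01}\).
\end{proof}

The quantum groups \(\SUq n\) are coamenable (see~\cite{Banica}).
If a coamenable compact quantum group acts on a \(\Cst\)-algebra with
nuclear fixed-point algebra, then that \(\Cst\)-algebra is nuclear
by~\cite{DLRZ}.  The maps~\(\Delta\) define ergodic actions of
\(\SUq3\) on the norm closures of \(\lambda_{10}(R_{10})\) and
\(\lambda_{01}(R_{01})\).  So these are nuclear, and \(N_{10}\)
and~\(N_{01}\) are injective.  Now Proposition~\ref{pro:vN} implies
Theorem~\ref{the:injective}.

\section{The completely positive section}
\label{sec:section}

We turn to the reduced \(\Cst\)-algebra.  Unlike \(L^\infty(\GG)\),
it remembers~\(\LL\):

\begin{lemma}
  \label{lem:quotient}
  The restriction map \(\Pol(\GG)\to\Pol(\LL)\) extends to a
  \(^*\)-homomorphism \(\pi\colon\Cont(\GG)\to\Cont(\LL)\) between
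  the reduced \(\Cst\)-algebras.
\end{lemma}

\begin{proof}
  The counit~\(\varepsilon\) of~\(P_{00}\) is weakly contained
  in~\(\Lambda_{00}\) by coamenability.  Hence
  \(\lambda_{11}\approx\lambda_{10}*\varepsilon*\lambda_{01}\) is
  weakly contained in
  \(\lambda_{10}*\Lambda_{00}*\lambda_{01}\approx\Lambda_{11}\).
\end{proof}

We decompose the fundamental representation of~\(\GG\) on
\(\CC^2\oplus V\) into blocks and define a determinant for its lower
right corner:
\[
  u=\begin{pmatrix}*&b\\ *&c\end{pmatrix},\qquad
  z\defeq\tfrac17(\omega^*\otimes1)c_{14}c_{24}c_{34}(\omega\otimes1)
  \in\Pol(\GG).
\]
Then \(b^*b+c^*c=1\), \(\norm{z}\le1\), \(\pi(c)=v\) and \(\pi(z)=1\).

\begin{lemma}
  \label{lem:minor}
  The following relations hold, the last two entrywise:
  \begin{equation}
    \label{eq:minor}
    c_{14}c_{24}c_{34}(\omega\otimes1)=\omega\otimes z,\qquad
    cz=zc,\qquad bz=q\,zb.
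  \end{equation}
  The sequence \((z^*)^nz^n\) converges in norm to an element
  \(g\in\Cont(\GG)\) with \(\pi(g)=1\).
\end{lemma}

\begin{proof}
  Define \(b_0,c_0,z_0\) in the same way for \(\SUq5\),
  using~\(\omega_0\).  We follow the usual convention for the
  generators of \(\Pol(\SUq5)\), where
  \(u_{ij}u_{kj}=q\,u_{kj}u_{ij}\) for \(i<k\).  Then~\(z_0\) is the
  quantum minor with rows and columns \(3,4,5\), and the analogues
  of~\eqref{eq:minor} for \(b_0,c_0,z_0\) are standard identities for
  quantum minors (see \cite{Parshall-Wang}*{Chapter~4}).
  Comultiplication and restriction give a \(^*\)-homomorphism
  \[
    \iota\colon P_{11}\to R_{10}\otimes P_{00}\otimes R_{01}.
  \]
  It is injective because \((h\otimes h\otimes h)\circ\iota\) is the
  faithful state~\(h\).  It maps~\(c\) to the matrix product
  \(v^{10}c_0v^{01}\) and~\(b\) to \(b_0v^{01}\), where the entries
  of each matrix are placed in their own tensor factor.  By
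  naturality, the third tensor power of~\(v^{01}\) maps~\(\omega\)
  to~\(\omega_0\), and that of~\(v^{10}\) maps~\(\omega_0\)
  to~\(\omega\).  So~\(\iota\) maps
  \(c_{14}c_{24}c_{34}(\omega\otimes1)\) to
  \(\omega\otimes(1\otimes z_0\otimes1)\).  Hence
  \(\iota(z)=1\otimes z_0\otimes1\), and~\eqref{eq:minor} follows.

  Let \(Y_1\defeq b_{14}c_{24}c_{34}\), \(Y_2\defeq b_{24}c_{34}\) and
  \(Y_3\defeq b_{34}\).  These are contractions with
  \(Y_kz=q\,zY_k\).  The relation \(b^*b+c^*c=1\) and the first
  equation in~\eqref{eq:minor} give
  \[
    1-z^*z=\frac17\sum_{k=1}^3(\omega^*\otimes1)Y_k^*Y_k(\omega\otimes1).
  \]
  Thus \(\norm{(z^*)^n(1-z^*z)z^n}\le3q^{2n}\).  So \((z^*)^nz^n\) is
  a Cauchy sequence.
\end{proof}

Let \(\mathcal P\subseteq\Pol(\LL)\) be the linear span of the
coefficients of \(v^{\otimes3k}\) for \(k\ge0\).  This is a unital
\(^*\)-subalgebra because \(\conj v\) is contained in \(v\otimes v\).
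The next proof uses the unitary asymptote of the contraction~\(z\),
a construction from single operator theory (see~\cite{SzNagy}).

\begin{proposition}
  \label{pro:section}
  There are a \(^*\)-representation~\(\sigma\) of \(\Pol(\LL)\) on a
  Hilbert space~\(\Kils\) and a contraction
  \(W\colon L^2(\GG)\to\Kils\) such that
  \(s(a)\defeq W^*\sigma(a)W\) satisfies
  \[
    s(a)\in\Cont(\GG)\quad\text{and}\quad\pi(s(a))=a
    \qquad\text{for all }a\in\mathcal P.
  \]
\end{proposition}

\begin{proof}
  Let \(\mathcal A\subseteq\Cont(\GG)\) be the unital algebra
  generated by the entries of~\(c\), without their adjoints.  It
  contains~\(z\) in its centre.  Let \(\Cont(\GG)\) act diagonally on
  the Hilbert space ultrapower of \(L^2(\GG)\) for a free ultrafilter
  on~\(\NN\).  Let~\(\Kils\) be the closed linear span of the classes
  of the bounded sequences
  \[
    (z^{n-k}a\xi)_{n\ge k},\qquad
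    a\in\mathcal A,\ k\in\NN,\ \xi\in L^2(\GG).
  \]
  This subspace is \(\mathcal A\)-invariant.  We write~\(\hat a\) for
  the restriction of \(a\in\mathcal A\) to it.  The entries of~\(b\)
  annihilate~\(\Kils\) because \(\norm{bz^n}\le q^n\).  So
  \(b^*b+c^*c=1\) implies that~\(\hat c\) is an isometry on
  \(V\otimes\Kils\).  Then~\(\hat z\) is an isometry by the first
  equation in~\eqref{eq:minor}.  Its range contains the vectors that
  span~\(\Kils\).  So~\(\hat z\) is unitary.

  Borel functional calculus gives a unitary~\(U\) with
  \(U^3=\hat z^{-1}\) that commutes with the entries of~\(\hat c\).
  The isometry \(\hat v\defeq\hat c(1\otimes U)\)
  satisfies~\eqref{eq:L_relation}.  Hence the range of
  \(\hat v_{14}\) contains \(\omega\otimes\Kils\).  The vectors
  \(\sum_i\omega_{ijk}e_i\) for \(j,k\in\ZZ/7\) span~\(V\) by the
  second equation in~\eqref{eq:web_relations}.  So~\(\hat v\) is
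  surjective.  Thus it is unitary, and there is a
  \(^*\)-representation~\(\sigma\) of \(\Pol(\LL)\) with
  \(\sigma(v)=\hat v\).

  Let \(p(v)\) be a product of \(3k\) entries of~\(v\) and let
  \(p(c)\) be the same product of entries of~\(c\).  Then
  \(\sigma(p(v))=\hat z^{-k}p(\hat c)\).  Define
  \(W\xi\defeq(z^n\xi)_n\).  For \(\xi,\eta\in L^2(\GG)\), we compute
  \[
    \langle\sigma(p(v))W\xi,W\eta\rangle
    =\lim_n\,\langle z^np(c)\xi,z^nz^k\eta\rangle
    =\langle(z^*)^kg\,p(c)\xi,\eta\rangle.
  \]
  So \(s(p(v))=(z^*)^kg\,p(c)\).  This belongs to \(\Cont(\GG)\) and
  is mapped to \(p(v)\) by~\(\pi\).
\end{proof}

\section{The approximation property}
\label{sec:AP}

It remains to prove Theorem~\ref{the:no_AP}.  We shall find a
functional on completely bounded maps
\(\Cont(\GG)\to L^\infty(\LL)\) that separates~\(\pi\) from the
finite-rank maps.

The irreducible representations~\(v_{(k,l)}\) of~\(\LL\) are labelled
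by the highest weights \(k,l\ge0\) of \(\mathrm{SU}(3)\), with
\(v=v_{(1,0)}\), and they obey the same fusion rules.  The
coefficients of~\(v_{(k,l)}\) lie in~\(\mathcal P\) if
\(k\equiv l\bmod3\).  Since~\(\LL\) is of Kac type, its Haar
state~\(h\) is a trace, the conjugate \(\conj x=(x_{ij}^*)\) of a
unitary representation~\(x\) is unitary, and dimensions agree with
quantum dimensions.  So
\(\dim v_{(k,l)}=[k+1][l+1][k+l+2]/[2]\), and
\begin{equation}
  \label{eq:dimension}
  C^{-1}q^{-2(k+l)}\le\dim v_{(k,l)}\le Cq^{-2(k+l)}.
\end{equation}
Here and below, \(C\) is an absolute constant that may change from
line to line.  We write \(\tr\) for the normalised trace on any
matrix algebra and \(\norm{\cdot}_2\) for the associated Hilbert
space norm.

Let \(T\colon\Cont(\GG)\to L^\infty(\LL)\) be completely bounded.  We
average \(T\circ s\) as in \cites{Haagerup-Kraus, Kraus-Ruan}.  That
is, for a unitary representation~\(x\) on a finite-dimensional
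space~\(\Hils_x\) with coefficients in~\(\mathcal P\), we let
\[
  m_T(x)\defeq(\Id\otimes h)\bigl((\Id\otimes Ts)(x)\cdot x^*\bigr)
  \in\Bound(\Hils_x),\qquad
  \varphi_T(k,l)\defeq\tr m_T(v_{(k,l)}).
\]
If \(S\in\Mor(x,y)\), then \(m_T(y)S=S\,m_T(x)\).  For
\(K\in\Bound(\Hils_x)\otimes\Bound(\Hils_y)\), let
\[
  \norm{K}_\circ\defeq\sup\bigl\{\abs{\tr(K(A\otimes B))}:
  \norm{A}_2\le1,\ \norm{B}_2\le1\bigr\}.
\]

\begin{lemma}
  \label{lem:Gram}
  Let \(x\) and~\(y\) have coefficients in~\(\mathcal P\).  Then
  \[
    \abs{\tr(K\,m_T(x\otimes y))}\le\norm{K}_\circ\norm{T}_\cb
    \qquad\text{for all }K\in\Bound(\Hils_x)\otimes\Bound(\Hils_y).
  \]
\end{lemma}

\begin{proof}
  By Proposition~\ref{pro:section}, \(Ts\) is the composite
  of~\(\sigma|_{\mathcal P}\) with a map on the \(\Cst\)-algebra
  generated by \(\sigma(\mathcal P)\) whose completely bounded norm is
  at most~\(\norm{T}_\cb\).  The factorisation theorem for completely
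  bounded maps gives a unital \(^*\)-representation~\(\tau\)
  of~\(\mathcal P\) and operators \(W_1,W_2\) from \(L^2(\LL)\) to
  its Hilbert space with \(Ts(a)=W_1^*\tau(a)W_2\) and
  \(\norm{W_1}\norm{W_2}\le\norm{T}_\cb\).  Let
  \(\Omega\in L^2(\LL)\) be the cyclic vector.  Since~\(h\) is a
  trace, the coefficient of the matrix unit \(e_{ii'}\otimes e_{jj'}\)
  in \(m_T(x\otimes y)\) is
  \[
    \sum_{\alpha,\beta}
    h\bigl(x_{i'\alpha}^*\,Ts(x_{i\alpha}y_{j\beta})\,y_{j'\beta}^*\bigr)
    =\langle\eta_{jj'},\xi_{ii'}\rangle,
  \]
  where
  \[
    \xi_{ii'}\defeq\sum_\alpha\tau(x_{i\alpha}^*)W_1x_{i'\alpha}\Omega,
    \qquad
    \eta_{jj'}\defeq\sum_\beta\tau(y_{j\beta})W_2y_{j'\beta}^*\Omega.
  \]
  The matrices \(\conj x\) and~\(y\) are unitary.  Therefore,
  \[
    \sum_{i,i'}\norm{\xi_{ii'}}^2
    =\sum_{i',\alpha}\norm{W_1x_{i'\alpha}\Omega}^2\le\norm{W_1}^2\dim x,
    \qquad
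    \sum_{j,j'}\norm{\eta_{jj'}}^2\le\norm{W_2}^2\dim y.
  \]
  Expanding these vectors in an orthonormal basis gives
  \(m_T(x\otimes y)=\sum_\nu A_\nu\otimes B_\nu\) with
  \(\sum\norm{A_\nu}_2^2\le\norm{W_1}^2\) and
  \(\sum\norm{B_\nu}_2^2\le\norm{W_2}^2\).  Now use the
  Cauchy--Schwarz inequality.
\end{proof}

Let \(k\ge l\ge1\) and take \(x\defeq v_{(k,0)}\) and
\(y\defeq v_{(l,0)}\).  Then
\[
  x\otimes y\cong\bigoplus_{j=0}^l v_{(k+l-2j,j)}.
\]
Let~\(\Pi_j\) be the projection onto the \(j\)th summand and let
\(K_j\defeq\Pi_j/\tr\Pi_j\).  The following estimate takes the place
of the estimates for maximal compact subgroups in \cites{Lafforgue,
  Lafforgue-dlS}.

\begin{lemma}
  \label{lem:Hoelder}
  If \(0\le j<l\), then \(\norm{K_j-K_{j+1}}_\circ\le Cq^j\).
\end{lemma}

\begin{proof}
  Let \(\mathcal Z\defeq\Mor(x\otimes y,x\otimes y)\), which has the
  basis \(\Pi_0,\dotsc,\Pi_l\).  Frobenius reciprocity is a linear
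  bijection
  \[
    \mathcal Z\to\Mor(\conj x\otimes x,y\otimes\conj y),\qquad
    K\mapsto K^\flat.
  \]
  It merely rearranges the matrix entries: \(e_{ii'}\otimes e_{jj'}\)
  becomes the matrix unit that maps \(\conj{e_i}\otimes e_{i'}\) to
  \(e_j\otimes\conj{e_{j'}}\).  So \(\norm{K}_\circ\) and
  \(\norm{K}_2\) are the operator norm and the unnormalised
  Hilbert--Schmidt norm of \((\dim x\dim y)^{-1/2}K^\flat\).  We have
  \[
    \conj x\otimes x\cong\bigoplus_{n=0}^kv_{(n,n)},\qquad
    y\otimes\conj y\cong\bigoplus_{n=0}^lv_{(n,n)}.
  \]
  Hence \((\mathcal Z,\norm{\cdot}_2)\) has an orthonormal basis
  \(E_0,\dotsc,E_l\) such that~\(E_n^\flat\) is a multiple of a
  partial isometry between the two copies of~\(v_{(n,n)}\).  Let
  \(D_n\defeq\dim v_{(n,n)}\).  Then
  \(\norm{\sum\gamma_nE_n}_\circ=\max_n\abs{\gamma_n}D_n^{-1/2}\) for
  \(\gamma_n\in\CC\).  Write \(E_n=D_n^{1/2}\sum_j\psi_n(j)\Pi_j\).
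  Then \(K_j=\sum_nD_n^{1/2}\conj{\psi_n(j)}E_n\), and so
  \begin{equation}
    \label{eq:max}
    \norm{K_j-K_{j+1}}_\circ
    =\max_{0\le n\le l}\abs{\psi_n(j)-\psi_n(j+1)}.
  \end{equation}
  By~\eqref{eq:dimension}, \(D_n\ge C^{-1}q^{-4n}\) and
  \(\tr\Pi_i\ge C^{-1}q^{2i}\).  Thus \(\norm{E_n}_2=1\) implies
  \begin{equation}
    \label{eq:psi_bound}
    \abs{\psi_n(i)}\le Cq^{2n-i}\qquad\text{for }0\le i,n\le l.
  \end{equation}
  This bounds the terms with \(n>j\) in~\eqref{eq:max} by~\(Cq^j\).

  For the other terms, we show that~\(\psi_n\) is a polynomial of
  degree at most~\(n\) in a suitable variable.  Let
  \(e\in\Mor(v\otimes v,v\otimes v)\) be \([2]\) times the projection
  onto the copy of~\(\conj v\).  Let~\(e\) act on the factors \(k\)
  and \(k+1\) of \(v^{\otimes k}\otimes v^{\otimes l}\), and let
  \(J\in\mathcal Z\) be the compression of this operator to
  \(x\otimes y\).  By quantum Schur--Weyl duality, the eigenvalue
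  of~\(J\) on~\(\Pi_j\) may be computed in the representation of the
  Hecke algebra for the Young diagram \((k+l-j,j)\).  This diagram has
  at most two rows.  So the representation factors through the
  Temperley--Lieb algebra, where~\(e\) becomes a cup-cap and the
  projections onto \(x\) and~\(y\) become Jones--Wenzl projections.
  The eigenvalue is~\(0\) for \(j=0\).  For \(j\ge1\), it is the ratio
  of the theta networks with the labels \((k,l,k+l-2j)\) and
  \((k-1,l-1,k+l-2j)\).  The formula for these networks
  in~\cite{Kauffman-Lins} gives
  \[
    J\Pi_j=\frac{[j][k+l+1-j]}{[k][l]}\,\Pi_j.
  \]
  This eigenvalue is a non-constant affine function of
  \[
    t_j\defeq q^{2j}+q^{2(k+l+1-j)}.
  \]
  Since \(j\le l\le k\), we have \(q^{2j}\le t_j\le(1+q^2)q^{2j}\).
  And \(q^2(1+q^2)<1/4\) gives \(t_{j+1}\le t_j/4\) for \(j<l\).  In
  particular, \(J\) has \(l+1\) different eigenvalues.

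  Say that \(K\in\mathcal Z\) \emph{passes through} a
  representation~\(U\) if \(K=(1_x\otimes S')(S\otimes1_y)\) with
  \(S\in\Mor(x,x\otimes U)\) and \(S'\in\Mor(U\otimes y,y)\).
  Then~\(K^\flat\) factors through~\(U\).  If \(K\) and~\(K'\) pass
  through \(U\) and~\(U'\), then \(KK'\) passes through
  \(U\otimes U'\).  The conjugate equations for~\(v\) show that~\(J\)
  passes through \(\conj v\otimes v\).  So \((J^n)^\flat\) factors
  through \((\conj v\otimes v)^{\otimes n}\), which contains
  no~\(v_{(m,m)}\) with \(m>n\).  Thus \(1,J,\dotsc,J^n\) lie in the
  span of \(E_0,\dotsc,E_n\) for \(n\le l\).  Being linearly
  independent, they form a basis of it.  Hence
  \(\psi_n(i)=Q_n(t_i)\) for \(0\le i\le l\), with a polynomial~\(Q_n\)
  of degree at most~\(n\).

  Lagrange interpolation gives
  \[
    Q_n(t)=\sum_{i=0}^n\psi_n(i)
    \prod_{\substack{0\le m\le n\\m\neq i}}\frac{t-t_m}{t_i-t_m}.
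  \]
  Let \(t\in\CC\) with \(\abs{t}\le2t_n\).  A factor with \(m>i\) has
  absolute value at most \(3t_m/(t_i-t_m)\le1\).  A factor with
  \(m<i\) has absolute value at most
  \((1+2\cdot4^{m-i})/(1-4^{m-i})\).  So the products are bounded by
  an absolute constant.  Then~\eqref{eq:psi_bound} gives
  \(\abs{Q_n(t)}\le Cq^n\) on this disc.  By Cauchy's estimate,
  \(\abs{Q_n'}\le Cq^n/t_n\) on \([0,t_n]\).  If \(n\le j\), this
  interval contains \(t_j\) and~\(t_{j+1}\), and we get
  \[
    \abs{\psi_n(j)-\psi_n(j+1)}\le Cq^nt_j/t_n\le Cq^{2j-n}\le Cq^j.
    \qedhere
  \]
\end{proof}

\begin{proposition}
  \label{pro:zigzag}
  If \(n\ge4\), then
  \(\abs{\varphi_T(n+1,n+1)-\varphi_T(n,n)}\le Cq^n\norm{T}_\cb\).
\end{proposition}

\begin{proof}
  Let \(k\ge l>j\ge0\) with \(k\) and~\(l\) divisible by~\(3\).  The
  naturality of~\(m_T\) gives
  \(\tr(K_j\,m_T(x\otimes y))=\varphi_T(k+l-2j,j)\).  So Lemmas
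  \ref{lem:Gram} and~\ref{lem:Hoelder} imply
  \begin{equation}
    \label{eq:move1}
    \abs{\varphi_T(k+l-2j,j)-\varphi_T(k+l-2j-2,j+1)}
    \le Cq^j\norm{T}_\cb.
  \end{equation}
  The isotypic projections of \(\conj y\otimes\conj x\) arise from
  those of \(x\otimes y\) by complex conjugation and the flip.  These
  operations preserve \(\norm{\cdot}_\circ\).  Hence we also get
  \begin{equation}
    \label{eq:move2}
    \abs{\varphi_T(j,k+l-2j)-\varphi_T(j+1,k+l-2j-2)}
    \le Cq^j\norm{T}_\cb.
  \end{equation}
  First use~\eqref{eq:move1} with \(j=n+1\),
  \(l=3\lfloor(n+1)/2\rfloor\) and \(k=3(n+1)-l\).  This compares the
  values at \((n+1,n+1)\) and \((n-1,n+2)\).  Then
  use~\eqref{eq:move2} with \(j=n-1\), \(l=3\lfloor n/2\rfloor\) and
  \(k=3n-l\).  This compares the values at \((n-1,n+2)\) and
  \((n,n)\).  In both cases, \(k\ge l>j\) because \(n\ge4\).
\end{proof}

Let \(L^1(\LL)\) be the predual of \(L^\infty(\LL)\).  The space of
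completely bounded maps \(\Cont(\GG)\to L^\infty(\LL)\) is
isometrically the dual of the operator space projective tensor
product \(\Cont(\GG)\mathbin{\widehat\otimes}L^1(\LL)\)
(see~\cite{Effros-Ruan}).  Let \(x^n_{ij}\) be the coefficients
of~\(v_{(n,n)}\) in an orthonormal basis and let
\[
  F_n\defeq\frac1{D_n}\sum_{i,j}s(x^n_{ij})\otimes
  h\bigl(\,\cdot\,(x^n_{ij})^*\bigr)
  \in\Cont(\GG)\mathbin{\widehat\otimes}L^1(\LL).
\]
Then \(\langle T,F_n\rangle=\varphi_T(n,n)\).
Proposition~\ref{pro:zigzag} says that
\(\norm{F_{n+1}-F_n}\le Cq^n\) for \(n\ge4\).  So~\(F_n\) converges
to an element~\(F\).  Since \(\pi\circ s\) is the identity
on~\(\mathcal P\), we have \(\varphi_\pi(n,n)=1\) for all~\(n\).  Thus
\begin{equation}
  \label{eq:F_pi}
  \langle\pi,F\rangle=1.
\end{equation}

Next let \(T=\psi(\cdot)a\) with \(\psi\in\Cont(\GG)^*\) and
\(a\in L^\infty(\LL)\).  The elements \(D_n^{1/2}x^n_{ij}\) are
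orthonormal in \(L^2(\LL)\), and \(\norm{s(x^n_{ij})}\le1\).  The
inequalities of Cauchy--Schwarz and Bessel give
\[
  \abs{\langle T,F_n\rangle}
  \le\frac1{D_n}\cdot D_n\norm{\psi}\cdot D_n^{-1/2}\norm{a}.
\]
This tends to~\(0\).  Hence \(\langle T,F\rangle=0\) for all bounded
finite-rank maps~\(T\).

By the definition of the projective tensor norm, we may write
\(F=\sum_\nu\alpha_\nu(X_\nu\otimes Y_\nu)\beta_\nu\) with square
matrices \(X_\nu\) over \(\Cont(\GG)\) and \(Y_\nu\) over
\(L^1(\LL)\), scalar rows~\(\alpha_\nu\) and scalar
columns~\(\beta_\nu\), such that
\(\sum\norm{\alpha_\nu}\norm{X_\nu}\norm{Y_\nu}\norm{\beta_\nu}<\infty\).
After rescaling, we may assume that \(\norm{X_\nu}\to0\) and
\(\sum\norm{\alpha_\nu}\norm{Y_\nu}\norm{\beta_\nu}\le1\).  Then
\(X\defeq\bigoplus_\nu X_\nu\) lies in
\(\Comp(\ell^2)\otimes\Cont(\GG)\), and
\(\abs{\langle T,F\rangle}\le\norm{(\Id\otimes T)(X)}\) for all
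completely bounded~\(T\).  If \(S\colon\Cont(\GG)\to\Cont(\GG)\) is
any bounded finite-rank map, then~\eqref{eq:F_pi} gives
\[
  1=\langle\pi\circ(\Id-S),F\rangle\le\norm{X-(\Id\otimes S)(X)}.
\]
So \(\Cont(\GG)\) does not have the OAP.  The reduced
\(\Cst\)-algebra of any discrete quantum group with AP has the OAP by
\cite{DKV}*{Proposition~6.12}.  Hence~\(\widehat\GG\) does not have
AP, and Theorem~\ref{the:no_AP} is proven.

\begin{remark}
  No other property of the von Neumann algebra alone can characterise
  AP.  Krajczok and So\l tan~\cite{Krajczok-Soltan} construct a
  compact quantum group~\(\HH\) for which \(L^\infty(\HH)\) is the
  injective factor~\(R_\infty\) of type \(\mathrm{III}_1\).  It is an
  infinite product of crossed products of quantum \(\mathrm{SU}(2)\)
  groups by Abelian groups, and so it is coamenable.  The von Neumann
  algebra of \(\GG\times\HH\times\TT\) is injective, has separable
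  predual and diffuse centre, and almost all factors in its central
  decomposition have type \(\mathrm{III}_1\).  By the uniqueness
  of~\(R_\infty\) (see~\cite{Haagerup}), it is isomorphic to
  \(R_\infty\vtens L^\infty(\TT)=L^\infty(\HH\times\TT)\).  The dual
  of \(\HH\times\TT\) is amenable.  The dual of
  \(\GG\times\HH\times\TT\) contains~\(\widehat\GG\), and so it lacks
  AP because AP passes to quantum subgroups by~\cite{DKV}.
\end{remark}

\end{document}
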